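# A universal exponent in the metric cotype dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mendel and Naor proved that a metric space either contains every finite metric space almost isometrically, or requires distortion $(\log n)^\alpha$ for some $n$-point spaces. Their exponent $\alpha>0$ depends on the host space, and they asked whether it can be taken to be a universal constant. We prove that $\alpha=1/2$ works, with a single sequence of finite spaces for all hosts. For the Wasserstein spaces $\mathcal P_p(\mathbb R^d)$, $1<p\le2$, we obtain the lower bound $(\log n/\log\log n)^{1-1/(2p)}$. This answers a question of Andoni, Naor and Neiman in the negative.

## 1. Introduction

For a finite metric space $M$, let $c_X(M)$ be the infimum of the distortions $\mathrm{Lip}(f)\,\mathrm{Lip}(f^{-1})$ of injections $f:M\to X$. For a family $\mathcal F$ of metric spaces, put $c_{\mathcal F}(M)=\inf_{X\in\mathcal F}c_X(M)$. A family, or a single space, is *non-universal* if $c_{\mathcal F}(M)>1$ for some finite $M$.

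### Previous results

Mendel and Naor [MN1, Theorem 1.6] proved that for every non-universal $\mathcal F$ there are $\alpha(\mathcal F)>0$ and arbitrarily large $n$-point spaces $M$ with $c_{\mathcal F}(M)\ge(\log n)^{\alpha(\mathcal F)}$. Their proof gives no lower bound on $\alpha(\mathcal F)$ that is uniform in $\mathcal F$. The *metric cotype dichotomy problem* asks whether a universal exponent $\alpha>0$ exists; see [MN2] and [ANN, Question 13]. By Bourgain's embedding theorem [Bo], such an exponent is at most $1$.

Andoni, Naor and Neiman proposed Wasserstein spaces as a route to a negative answer. For $1<p\le2$ they showed that some $n$-point spaces require distortion of order at least $(\log n)^{1-1/p}$ in $\mathcal P_p(\mathbb R^3)$ [ANN, Theorem 2]. They asked whether this distortion suffices for every $n$-point space [ANN, Question 14].

For the class of nonnegatively curved Alexandrov spaces, the lower bound $\sqrt{\log n}$ follows from Ohta's Markov type theorem [Oh]. The optimal scale in the metric cotype inequality for this class was recently determined [SZ]. However, the $\ell_\infty$ grids to which that inequality applies embed in Hilbert space with distortion $O(\sqrt{\log n})$. I know of no previous improvement of any of these exponents.

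One difficulty is that $\mathcal P_p(\mathbb R^3)$ contains the $1/p$-snowflake of every finite metric space almost isometrically [ANN, Theorem 1]. Certain Banach spaces of finite cotype have the same property [CL]. Hence spaces of polylogarithmic aspect ratio, such as expanders and Hamming cubes, cannot give a universal exponent.

### New results

**Theorem 1.** *There is a sequence of metric spaces $M_n$, with $|M_n|=n$, such that for every non-universal family $\mathcal F$ there is $\varepsilon>0$ with*
$$c_{\mathcal F}(M_n)\ge(\log n)^{\frac12+\varepsilon}\qquad\text{for all sufficiently large }n.$$

Thus the metric cotype dichotomy problem has a positive answer, with $\alpha=1/2$. The theorem applies, for example, to every Banach space of finite cotype.

For a map $g$ into $X$, write $d_g(x,y)=d_X(g(x),g(y))$. A space $X$ has *Markov type $p$ with constant $K$* [Ba] if
$$\mathbb E\,d_g(Z_0,Z_t)^p\le K^p\,t\;\mathbb E\,d_g(Z_0,Z_1)^p$$
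for every stationary reversible finite Markov chain $(Z_t)$, every $t$, and every $X$-valued map $g$ on the states. It has *Enflo type $p$ with constant $K$* if every $g:\{0,1\}^r\to X$ satisfies
$$\mathbb E\,d_g(x,\bar x)^p\le K^p\sum_{i=1}^r\mathbb E\,d_g(x,x\oplus e_i)^p,$$
where $x$ is uniform and $\bar x$ is its antipode.

**Theorem 2.** *Let $1<p\le2$, and let $X$ have Markov type $p$ or Enflo type $p$ with constant $K$. Then the same spaces $M_n$ satisfy*
$$c_X(M_n)\ge c(p,K)\Big(\frac{\log n}{\log\log n}\Big)^{1-\frac1{2p}}\qquad(n\ge3),$$
*where $c(p,K)>0$.*

For $p\le2$, Euclidean space has Markov type $p$ with constant $1$, because its $p/2$-snowflake embeds in Hilbert space. This property passes to the $L^p$-Wasserstein space with the same constant [Zo, Theorem 1]. Nonnegatively curved Alexandrov spaces have Markov type $2$ with a universal constant [Oh]. We therefore obtain the following.

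**Corollary 3.** *For $1<p\le2$ and every $d$, the distortion of $M_n$ in $\mathcal P_p(\mathbb R^d)$ is at least $c(p)(\log n/\log\log n)^{1-1/(2p)}$. So [ANN, Question 14] has a negative answer for every $p\in(1,2]$. The distortion of $M_n$ in any nonnegatively curved Alexandrov space is at least $c\,(\log n/\log\log n)^{3/4}$.*

We do not decide the stronger question of whether $\alpha=1$ is a universal exponent.

### Method

The construction resembles an argument of Takatsu and Yokota [TY]. They show that the $L^2$-Wasserstein space over a cone is a cone, and that a Euclidean factor of the base splits it into translations and centred measures. In [TY, Lemma 4.1] they use the cone structure by moving far along rays, where a bounded offset from the vertex becomes negligible. For cones that do not branch at the vertex, they deduce that the rank does not grow along the tower $X,\mathcal P_2(X),\mathcal P_2(\mathcal P_2(X)),\dots$.

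A similar effect appears in our finite setting, though none of their theorems is needed in the proofs. Iterating a $k$-dimensional cotype inequality normally multiplies the dimension by $k$ at each step. This is why the exponent in [MN1] depends on the host. We instead build a tower of the form
$$Y_{j+1}=(\text{a box in a lattice of translations})+R^{-1}\cdot(\text{a set of offsets built from }Y_j).$$
Over a long translation the offset becomes negligible. The next level therefore works only with the new lattice, whose rank we choose afresh. The rank then grows like $4^j$ instead of $k^j$.

Section 3 carries this out and gives distortion $\sqrt{\log n/\log\log n}$. Section 4 gains a further power of $\log n$ by gluing copies of $Y_j$ together.

Alternating an amplification step with a size reduction is familiar from the zigzag product [RVW, MN3]. We also use the standard polynomial construction of almost disjoint sets (see [NW]) and a greedy large-girth argument in the style of Erdős and Sachs.

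## 2. Preliminaries

Vectors and matrices carry the supremum norm $\|\cdot\|$ of their entries. For a real random variable $\zeta$, put $\|\zeta\|_2=(\mathbb E\zeta^2)^{1/2}$. All random variables take finitely many values. We write $[k]=\{1,\dots,k\}$.

The only substantial external input to Theorems 1 and 2 is the following result.

**Theorem (Mendel–Naor [MN1, Theorem 1.5]).** *If $X$ is non-universal, there are $q,\Gamma<\infty$ with the following property. For every $k$ there is $h\ge1$ such that every $g:\mathbb Z_{2h}^k\to X$ satisfies*
$$\|d_g(x,x+he_I)\|_2\le 2h\,\Gamma k^{-1/q}\,\|d_g(x,x+\epsilon)\|_2 .$$
*Here $x\in\mathbb Z_{2h}^k$, $I\in[k]$ and $\epsilon\in\{-1,0,1\}^k$ are independent and uniform.*

In [MN1] this is stated in contrapositive form: if no such $q,\Gamma$ exist, then $X$ contains all finite $\ell_\infty$ grids almost isometrically. It then contains all finite metric spaces almost isometrically.

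For integers $k\ge2$ and $h\ge1$, let $\mathcal C(k,h)$ be the class of metric spaces $X$ such that every $g:\mathbb Z_{2h}^k\to X$ satisfies
$$\|d_g(x,x+he_I)\|_2\le \frac h{16}\,\|d_g(x,x+\epsilon)\|_2. \tag{1}$$
This class is invariant under rescaling of the metric.

**Lemma 4.** *Every non-universal family $\mathcal F$ is contained in some $\mathcal C(k,h)$.*

*Proof.* Take a finite $M$ of diameter $1$ with $c_{\mathcal F}(M)>1$. Take one copy of each finite subset of a member of $\mathcal F$, up to isometry, and rescale it to have diameter at most $1$. Let $X$ be the disjoint union of these pieces, with distance $1$ between points of different pieces.

Give $M'=M\times\{0,1,2,3\}$ the maximum metric. It has diameter $3$ and is connected by steps of length at most $1$. So an embedding of $M'$ in $X$ that meets two pieces has distortion at least $3$. An embedding into one piece has distortion at least $c_{\mathcal F}(M)$. Hence $X$ is non-universal.

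Apply the Mendel–Naor theorem to $X$ with $k$ so large that $2\Gamma k^{-1/q}\le1/16$. Inequality (1) is scale invariant and involves finitely many points, so it passes from $X$ to every member of $\mathcal F$. ∎

From now on $k$ and $h$ are fixed. Implied constants may depend on them and on nothing else. We first transfer (1) from a torus to a box.

**Lemma 5.** *There are random elements $(W^*,I,\ell)$ and $(W,\sigma)$, with laws depending only on $k$ and $h$, such that:*

- *$I$ is uniform on $[k]$, $\ell\in[h]$, and $\sigma$ is uniform on $\{-1,0,1\}^k$;*
- *the points $W^*$, $W^*+\ell e_I$, $W$ and $W+\sigma$ lie in $\{0,\dots,h\}^k$;*
- *for every $X\in\mathcal C(k,h)$ and $g:\{0,\dots,h\}^k\to X$,*
$$\big\|\ell^{-1}d_g(W^*,W^*+\ell e_I)\big\|_2\le\tfrac14\,\|d_g(W,W+\sigma)\|_2. \tag{2}$$

*Proof.* Let $\tau(a)=\operatorname{dist}(a,2h\mathbb Z)$, applied coordinatewise. With $x,I,\epsilon$ as in (1), put $W=\tau(x)$ and $\sigma=\tau(x+\epsilon)-\tau(x)$. The increments of $\tau$ are $+1$ and $-1$ equally often, so $\sigma$ is uniform.

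The points $\tau(x)$ and $\tau(x+he_I)$ differ only in coordinate $I$, and there by $\ell=|h-2\tau(x_I)|$. The event $\{\ell\ge h/2\}$ is independent of $I$ and has probability $(2\lfloor h/4\rfloor+1)/h\ge1/4$. Define $(W^*,I,\ell)$ by conditioning on this event, with $W^*$ the lower of the two points.

The left side of (2) is then at most $\frac2h\cdot2\,\|d_{g\circ\tau}(x,x+he_I)\|_2$. Now apply (1) to $g\circ\tau$. ∎

For positive integers $D,R,S$, put
$$Q(D,R,S)=[-S,S]^D\cap R^{-1}\mathbb Z^D .$$

**Lemma 6.** *Let $Z$ be uniform on $Q=Q(D,R,S)$ and let $\eta$ be independent of $Z$. For each value of $\eta$, let $u_\eta,u'_\eta\in R^{-1}\mathbb Z^D$ satisfy $\|u_\eta-u'_\eta\|\le H$, and let $\psi_\eta$ be a $[0,1]$-valued function on $(Q+u_\eta)\cup(Q+u'_\eta)$. Then*
$$\|\psi_\eta(Z+u_\eta)\|_2\le\|\psi_\eta(Z+u'_\eta)\|_2+\sqrt{DH/S}.$$

*Proof.* The proportion of $Q+u_\eta$ lying outside $Q+u'_\eta$ is at most $DHR/(2SR+1)\le DH/S$. So the two second moments differ by at most $DH/S$. ∎

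Next we approximate the unit vectors of $\ell_\infty^{[k]^j}$ by vectors in a lattice of small rank.

**Lemma 7.** *For each $j\ge0$ there are an integer $D_j\le4k^24^j$, a linear contraction $A_j:\ell_\infty^{D_j}\to\ell_\infty^{[k]^j}$, and vectors $a_\theta\in\{0,1\}^{D_j}$ for $\theta\in[k]^j$, such that $v_\theta=A_ja_\theta$ satisfies*
$$(v_\theta)_\theta=\|v_\theta\|=1,\qquad\|v_\theta-e_\theta\|\le2^{-j}.$$

*Proof.* Take a prime $P$ with $k2^j<P\le2k2^j$, and put $D_j=P^2$. There are $P^k\ge k^j$ polynomials of degree less than $k$ over $\mathbb F_P$. Assign a different one to each $\theta$, and let $a_\theta$ be the indicator of its graph in $\mathbb F_P^2$. Each graph has $P$ points, and two graphs share fewer than $k$ points. Put $(A_jx)_\theta=\langle a_\theta,x\rangle/P$. ∎

## 3. The tower

Put $H_j=4^jD_j$.

**Proposition 8.** *For each $j\ge0$ there are a positive integer $R_j$ and a finite set $Y_j\subset\ell_\infty^{[k]^j}$ with the following properties.*

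**(a)** *$Y_j$ contains $A_jQ(D_j,R_j,H_j+1)$, and $\|y\|\le H_j+2$ for all $y\in Y_j$.*

**(b)** *$\log|Y_j|=O((j+1)4^j)$.*

**(c)** *Let $U_j\in Q(D_j,R_j,H_j)$ and $\Theta\in[k]^j$ be independent and uniform. For every $X\in\mathcal C(k,h)$ and every $1$-Lipschitz $f:Y_j\to X$,*
$$\|d_f(A_jU_j,\;A_jU_j+v_\Theta)\|_2\le20\cdot2^{-j}.$$

The pairs in (c) are at distance $1$, so (c) already gives $c_X(Y_j)\ge2^j/20$.

*Proof.* Take $R_0=1$ and $Y_0=A_0Q(D_0,1,H_0+1)$. Then (a) and (c) hold trivially.

Suppose level $j$ satisfies (a) and (c). We omit the index $j$, use a prime for the index $j+1$, and put $\delta=2^{-j}$.

Regard elements of $\ell_\infty^{[k]^{j+1}}$ as matrices with $k$ columns, and write $y\otimes t=(y_\theta t_i)_{\theta,i}$. Let $\hat A:\ell_\infty^{kD}\to\ell_\infty^{[k]^{j+1}}$ apply $A$ to each column. It is a contraction, and $\hat A(a\otimes t)=Aa\otimes t$. Define
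$$S=4^jkD(H+h),\qquad\rho=S+2H+h+3,\qquad R'=2^j\,h!\,\rho,$$
$$F=\hat A\,Q(kD,R,S+H+h+1)+\{y\otimes\epsilon:\ y\in Y,\ \epsilon\in\{-1,0,1\}^k\},$$
$$Y'=A'Q(D',R',H'+1)+F/R'.$$
The sums are Minkowski sums. Taking $\epsilon=0$ shows that $F$ contains $\hat AQ(kD,R,S+H+h+1)$, and in particular contains $0$. Every element of $F$ has norm at most $\rho$, and $\rho/R'\le\delta$. This proves (a) for $Y'$.

We prove (c) in three steps.

**Step 1: apply the cotype inequality on $F$.** Let $X\in\mathcal C(k,h)$, and let $f:F\to X$ be $1$-Lipschitz. Let $Z$ be uniform on $Q(kD,R,S)$. Take $Z$, $U$, $\Theta$, $(W,\sigma)$ and $(W^*,I,\ell)$ to be independent. For $z\in Q(kD,R,S+H+h)$, put
$$\psi_{\theta,\epsilon}(z)=d_f(\hat Az,\;\hat Az+v_\theta\otimes\epsilon)\in[0,1].$$

For fixed values $z$ of $Z$ and $\epsilon$ of $\sigma$, the map $y\mapsto f(\hat Az+y\otimes\epsilon)$ is $1$-Lipschitz on $Y$. Applying (c) to it and averaging gives
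$$\|\psi_{\Theta,\sigma}(Z+U\otimes\sigma)\|_2\le20\delta .$$
The shifts $U\otimes\sigma$ and $a_\Theta\otimes W$ differ by at most $H+h$ in norm. By Lemma 6 and the choice of $S$,
$$\|\psi_{\Theta,\sigma}(Z+a_\Theta\otimes W)\|_2\le21\delta .$$

Now fix values $z$ of $Z$ and $\theta$ of $\Theta$, and apply (2) to $g(t)=f(\hat Az+v_\theta\otimes t)$. For this map,
$$d_g(W,W+\sigma)=\psi_{\theta,\sigma}(z+a_\theta\otimes W).$$
Put $\xi=\hat AZ+v_\Theta\otimes W^*$. Averaging over $z$ and $\theta$ gives
$$\big\|\ell^{-1}d_f(\xi,\;\xi+\ell\,v_\Theta\otimes e_I)\big\|_2\le\tfrac{21}4\delta. \tag{3}$$
Both points in (3) lie in $F$. The index $\Theta'=(\Theta,I)$ is uniform on $[k]^{j+1}$. The joint law of $(\xi,\ell,\Theta')$ does not depend on $f$ or $X$.

**Step 2: replace the change of offset by a translation.** Now let $f:Y'\to X$ be $1$-Lipschitz. Let $U'$ be uniform on $Q(D',R',H')$ and independent of $(\xi,\ell,\Theta')$.

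For each value $u$ of $U'$, the map $x\mapsto f(A'u+x/R')$ is $1$-Lipschitz on $F$ once the metric of $X$ is multiplied by $R'$. So (3) gives
$$\Big\|\frac{R'}\ell\,d_f\Big(A'U'+\frac\xi{R'},\;A'U'+\frac{\xi+\ell\,v_\Theta\otimes e_I}{R'}\Big)\Big\|_2\le\tfrac{21}4\delta. \tag{4}$$

Define the random function
$$\chi(u)=\frac{R'}\ell\,d_f\Big(A'u+\frac\xi{R'},\;A'\Big(u+\frac{\ell\,a'_{\Theta'}}{R'}\Big)+\frac\xi{R'}\Big)\in[0,1].$$
It is defined whenever both $u$ and $u+\ell a'_{\Theta'}/R'$ lie in $Q(D',R',H'+1)$.

By Lemma 7, the vectors $v_\Theta\otimes e_I$ and $v'_{\Theta'}$ lie within $\delta$ and $\delta/2$ of $e_{\Theta'}$, respectively. Hence the second point in (4) and the second point in $\chi(U')$ are at distance at most $\frac32\delta\ell/R'$. Therefore
$$\|\chi(U')\|_2\le\tfrac{21}4\delta+\tfrac32\delta=\tfrac{27}4\delta. \tag{5}$$

**Step 3: translate far and discard the offset.** The two points in $\chi(u)$ have the same offset $\xi/R'$, so these moves can be concatenated. Note that $\ell$ divides $R'$. Given all the other variables, let $J$ be uniform on $\{0,\dots,R'/\ell-1\}$. By the triangle inequality,
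$$d_f\Big(A'U'+\frac\xi{R'},\;A'U'+v'_{\Theta'}+\frac\xi{R'}\Big)\le\mathbb E_J\,\chi\Big(U'+\frac{J\ell\,a'_{\Theta'}}{R'}\Big).$$

The shift on the right is independent of $U'$ and has norm at most $1$. Also $\sqrt{D'/H'}=\delta/2$. By Jensen's inequality, Lemma 6 and (5), the right side has $L_2$ norm at most $\frac{29}4\delta$.

Deleting $\xi/R'$ moves each of the two points on the left by at most $\delta$. Thus
$$\|d_f(A'U',\;A'U'+v'_{\Theta'})\|_2\le\tfrac{37}4\delta<20\cdot2^{-(j+1)}.$$
This is (c) at level $j+1$.

**Cardinality.** The numbers $S$, $\rho$ and $R'$ were defined without reference to $R$. So the logarithms of $H,S,R,H',R'$ are all $O(j+1)$, while $D,D'=O(4^j)$. From
$$|Y'|\le\big(2R'(H'+1)+1\big)^{D'}\,\big(2R(S+H+h+1)+1\big)^{kD}\,3^k\,|Y|$$
we get $\log|Y_{j+1}|\le\log|Y_j|+O((j+1)4^j)$. Summing over the levels proves (b). ∎

## 4. Amplification

Graphs may have loops and multiple edges. For a graph $G=(V,E)$ and a map $g:V\to X$, put
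$$\mathcal E(g)=\Big(\frac1{|E|}\sum_{uv\in E}d_g(u,v)^2\Big)^{1/2}.$$
The next proposition builds a space containing many copies of $G$, whose edges are made from the contracted pairs of Proposition 8.

**Proposition 9.** *Let $j,r\ge1$ and $d\ge2$ be integers. Let $G=(V,E)$ be a finite connected graph with $E\neq\emptyset$, diameter at most $r$, and degrees at most $d$. There is a finite metric space $\mathcal N$ with*
$$\log|\mathcal N|=O\big(j4^j+\log|E|+2^jr(j+\log d)\big)$$
*and the following property. For every $X\in\mathcal C(k,h)$ and every $1$-Lipschitz $f:\mathcal N\to X$, there is a map $\iota:V\to\mathcal N$ such that*
$$d_{\mathcal N}(\iota u,\iota v)\ge d_G(u,v)\quad\text{for all }u,v\in V,\qquad\mathcal E(f\circ\iota)\le64\cdot2^{-j}.$$

*Proof.* Put $\delta=2^{-j}$.

**Colours.** Let $(y^-,y^+)=(A_jU_j,\,A_jU_j+v_\Theta)$ be the random pair of Proposition 8. Give it the colour $(\Theta,\lfloor2y^-_\Theta\rfloor)$. The number $m$ of colours that occur is at most $k^j(4H_j+1)$, so $\log m=O(j)$.

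For a colour $b$, let $Y_b^\pm\subset Y_j$ be the set of values of $y^\pm$ that occur with colour $b$. Since $y^+_\Theta=y^-_\Theta+1$,
$$\operatorname{dist}(Y_b^-,Y_b^+)\ge\tfrac12. \tag{6}$$

**Sheets.** Subdivide each edge of $G$ once, obtaining $G'=(V',E')$. Each $e\in E'$ has one endpoint $e^-\in V$ and one endpoint $e^+\notin V$. Call two distinct edges of $G'$ adjacent if they share an endpoint. The resulting graph on $E'$ has degrees less than $2d$ and diameter at most $2r+1$.

Put
$$L=2^jr+2r+1,\qquad N=(2md)^L,$$
and let $\Omega$ be a set with $2N|E'|$ elements.

A *sheet* is an injection $s:E'\to\Omega$ together with a colour. A collection of sheets defines a labelled graph on $\Omega$: for each sheet $s$ and each adjacent pair $e,e'$, join $s(e)$ to $s(e')$ by an edge labelled $s$. We choose $N$ sheets of each colour, one after another, subject to two rules:

1. Sheets of the same colour have disjoint images.
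2. The points of each new sheet are at mutual distance greater than $L$ in the graph defined by the earlier sheets.

This is possible. By the first rule all degrees are less than $2md$, so a ball of radius $L$ has at most $N$ points. At each stage, at least $N|E'|$ points are unused by the current colour. So the $|E'|$ points of the new sheet can be chosen greedily.

The final graph has the following property.

> $(*)$ Suppose a walk has at most $2^jr$ edges, none labelled $s$, and starts and ends in the image of $s$. Then its two ends coincide.

To see this, take a shortest counterexample for $s$. It is a simple path whose interior avoids the image of $s$. Close it by a shortest path of edges labelled $s$. This gives a simple cycle of length at most $L$ carrying at least two labels. Let $s'$ be the most recently chosen sheet among these labels. A maximal arc of the cycle with no edge labelled $s'$ joins two distinct points of $s'$ and uses only earlier sheets. This contradicts the second rule.

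**The space.** Form a weighted graph on $\mathcal N=\Omega\times Y_j$ with two kinds of edges.

- Join $(\omega,y)$ to $(\omega,y')$ by an edge of length $\|y-y'\|$.
- Let $s$ be a sheet of colour $b$, and let $e_1\ne e_2$ be edges of $G'$. Join $(s(e_1),y)$ to $(s(e_2),y)$ by a *link* of length $\delta$, labelled $s$, if $e_1^-=e_2^-$ and $y\in Y_b^-$, or if $e_1^+=e_2^+$ and $y\in Y_b^+$.

Let $d_{\mathcal N}$ be the minimum of $r$ and the path distance. Then
$$\log|\mathcal N|=\log|Y_j|+\log(4|E|)+L\log(2md),$$
which gives the stated size bound.

**Distances in a sheet.** Fix a sheet $s$ of colour $b$. For $w\in V'$, define
$$\Pi_s(w)=\{(s(e),y):e^-=w,\ y\in Y_b^-\}\cup\{(s(e),y):e^+=w,\ y\in Y_b^+\}.$$
We claim that
$$d_{\mathcal N}(\Pi_s(u),\Pi_s(v))\ge d_G(u,v)\qquad(u,v\in V). \tag{7}$$

Put $\lambda(y)=\min\{1,2\operatorname{dist}(y,Y_b^-)\}$. On $s(E')\times Y_j$, define
$$\Psi(s(e),y)=\tfrac12\Big[(1-\lambda(y))\,d_{G'}(u,e^-)+\lambda(y)\,d_{G'}(u,e^+)\Big].$$
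This function is $1$-Lipschitz in $y$. By (6), it equals $\frac12d_{G'}(u,w)$ on $\Pi_s(w)$. So it vanishes on $\Pi_s(u)$, equals $d_G(u,v)$ on $\Pi_s(v)$, and is unchanged by links labelled $s$.

Consider a path from $\Pi_s(u)$ to $\Pi_s(v)$ of length less than $r$. It contains at most $2^jr$ links. Delete the links labelled $s$. Each remaining piece projects to a walk on $\Omega$ to which $(*)$ applies. So the piece runs from some point $(s(e),y)$ to a point $(s(e),y')$ with the same $e$.

Links do not change the second coordinate. The piece therefore has length at least $\|y-y'\|$, which is at least the change of $\Psi$ between its ends. Summing over the pieces shows that the path has length at least $d_G(u,v)$. Since $d_G(u,v)\le r$, this proves (7).

**Choosing a copy of $G$.** Let $f:\mathcal N\to X$ be $1$-Lipschitz. Choose $(y^-,y^+)$ with its colour, then a uniform sheet $s$ of that colour, and then a uniform $e\in E'$. Given the pair and its colour, $s(e)$ is uniform on a subset containing half of $\Omega$. Each map $y\mapsto f(\omega,y)$ is $1$-Lipschitz on $Y_j$, so Proposition 8(c) gives
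$$\mathbb E\,d_f\big((s(e),y^-),(s(e),y^+)\big)^2\le\frac2{|\Omega|}\sum_{\omega\in\Omega}\mathbb E\,d_f\big((\omega,y^-),(\omega,y^+)\big)^2\le2(20\delta)^2 .$$
Fix values of $y^-,y^+,s$ for which the average over $e$ obeys this bound.

For each $w\in V'$, choose an edge $e_w$ containing $w$. Put $\iota(w)=(s(e_w),y^-)$ if $w\in V$, and $\iota(w)=(s(e_w),y^+)$ otherwise. Then $\iota(w)\in\Pi_s(w)$, so (7) gives the required lower bound on distances.

For each $e\in E'$, the point $\iota(e^\pm)$ is within $\delta$ of $(s(e),y^\pm)$. Hence the root mean square of $d_f(\iota e^-,\iota e^+)$ over $E'$ is at most $(20\sqrt2+2)\delta<32\delta$. Each edge of $G$ consists of two edges of $G'$. The restriction of $\iota$ to $V$ therefore satisfies $\mathcal E(f\circ\iota)\le64\delta$. ∎

## 5. Proofs of the theorems

We apply Proposition 9 with $r=2^j$ to two graphs. When estimating the distortion of an embedding $f$, we rescale the target so that $\mathrm{Lip}(f)=1$.

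### Tori

This step is a version of the tensor power argument of [MN1]. Put
$$T=h!,\qquad t=\lfloor j/\log_2(kT)\rfloor,$$
and assume $j$ is large enough that $t\ge1$. Let $G$ have the vertex set $V=(\mathbb Z_{2T^t})^{[k]^t}$. For each $x\in V$ and each tuple $\epsilon^1,\dots,\epsilon^t\in\{-1,0,1\}^k$, include one edge from $x$ to $x+\epsilon^1\otimes\dots\otimes\epsilon^t$.

The generators include all unit vectors, so the diameter is at most $(kT)^t\le2^j$. The degrees are $2\cdot3^{kt}$, and $\log|E|=O(2^j)$. Proposition 9 gives a space $\mathcal N_j^{\rm tor}(k,h)$ whose cardinality has logarithm $O(j4^j)$.

Let $f$ embed this space in some $X\in\mathcal C(k,h)$. Take $\iota$ from Proposition 9 and put $g=f\circ\iota$. With $x$ uniform on $V$, define the subadditive function
$$\phi(u)=\|d_g(x,x+u)\|_2 .$$

Given $u_1,\dots,u_k\in V$, apply (2) to the map $w\mapsto g(x+\sum_iw_iu_i)$ and average over $x$. Since $\ell$ divides $T$, subadditivity gives $\phi(Tu)/T\le\phi(\ell u)/\ell$. We obtain
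$$\|\phi(Tu_I)\|_2\le\frac T4\,\Big\|\phi\Big(\sum_i\sigma_iu_i\Big)\Big\|_2. \tag{8}$$

Let $I_1,\dots,I_t\in[k]$ and $\sigma^1,\dots,\sigma^t\in\{-1,0,1\}^k$ be independent and uniform. For $0\le a\le t$, put
$$\Phi_a=\big\|\phi\big(T^a\,e_{I_1}\otimes\dots\otimes e_{I_a}\otimes\sigma^{a+1}\otimes\dots\otimes\sigma^t\big)\big\|_2 .$$
Applying (8) in factor $a+1$, with the other factors fixed, gives $\Phi_{a+1}\le(T/4)\Phi_a$. Also $\Phi_0=\mathcal E(g)\le64\cdot2^{-j}$. Hence there are a vertex $x$ and a unit vector $e$ with
$$d_g(x,x+T^te)\le64\cdot2^{-j}(T/4)^t .$$

An edge of $G$ changes each coordinate by at most $1$, so $d_G(x,x+T^te)\ge T^t$. With $\beta=2/\log_2(kT)>0$, it follows that
$$c_X\big(\mathcal N_j^{\rm tor}(k,h)\big)\ge\frac{2^j4^t}{64}\ge\frac{2^{(1+\beta)j}}{256}\qquad(X\in\mathcal C(k,h)). \tag{9}$$

### Cubes

Let $G$ be the Hamming cube $\{0,1\}^r$ with $r=2^j$, $j\ge1$. Proposition 9 gives a space $\mathcal N_j^{\rm cube}(k,h)$ whose cardinality again has logarithm $O(j4^j)$.

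Let $\mathcal F_{p,K}$ be the family of spaces satisfying the hypothesis of Theorem 2. For each $X\in\mathcal F_{p,K}$ there is a random pair $(x,x')$ in the cube such that
$$\mathbb E\,d_G(x,x')\ge\frac r4,\qquad\mathbb E\,d_g(x,x')\le Kr^{1/p}\,\mathcal E(g)\quad\text{for all }g:\{0,1\}^r\to X. \tag{10}$$
For Enflo type, take a uniform antipodal pair. For Markov type, take the endpoints of $r$ steps of the stationary simple random walk; their expected distance is $\frac r2\big(1-(1-2/r)^r\big)\ge r/4$. In both cases the second inequality follows from the definition and Jensen's inequality, since $1<p\le2$.

By (10), $c_X(\{0,1\}^r)\ge r^{1-1/p}/(4K)$. So $\mathcal F_{p,K}$ is non-universal. By Lemma 4 it lies in some $\mathcal C(k,h)$, with $k$ and $h$ depending only on $p$ and $K$.

Suppose $f$ embeds $\mathcal N_j^{\rm cube}(k,h)$ in $X\in\mathcal F_{p,K}$ with distortion $\Lambda$. Applying (10) to $g=f\circ\iota$ gives $r/(4\Lambda)\le64Kr^{1/p}2^{-j}$. Thus
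$$c_X\big(\mathcal N_j^{\rm cube}(k,h)\big)\ge\frac{2^{(2-1/p)j}}{256K}\qquad(X\in\mathcal F_{p,K}). \tag{11}$$

### One sequence for all hosts

The spaces $\mathcal N_j^{\rm tor}(k,h)$ and $\mathcal N_j^{\rm cube}(k,h)$ depend only on $j,k,h$. Given $n$, take all of them that have $j,k,h\le n^{1/8}$ and at most $\sqrt n$ points.

There are none if $n<256$, because $k\ge2$. If $n\ge256$, they have at most $2n^{7/8}\le n$ points in total. Let $M_n$ be their disjoint union, padded with singletons to exactly $n$ points, with one sufficiently large distance between different pieces.

Fix $k$ and $h$. Both spaces have at most $\exp(Cj4^j)$ points, for some $C=C(k,h)$. Let $j$ be the largest integer with $Cj4^j\le\frac12\log n$. For large $n$, the space $M_n$ contains both $\mathcal N_j^{\rm tor}(k,h)$ and $\mathcal N_j^{\rm cube}(k,h)$ isometrically, and
$$4^j\ge c(k,h)\,\frac{\log n}{\log\log n}. \tag{12}$$

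If $\mathcal F$ is non-universal, choose $k,h$ by Lemma 4. Then (9) and (12) give $c_{\mathcal F}(M_n)\ge(\log n)^{1/2+\beta/4}$ for large $n$. This proves Theorem 1.

Likewise, (11) and (12) prove Theorem 2 for $n\ge n_0(p,K)$. Distortion is always at least $1$, so decreasing $c(p,K)$ covers the remaining $n$. ∎

## References

[ANN] A. Andoni, A. Naor, O. Neiman, *Snowflake universality of Wasserstein spaces*, Ann. Sci. Éc. Norm. Supér. 51 (2018), 657–700. Numbering follows arXiv:1509.08677.

[Ba] K. Ball, *Markov chains, Riesz transforms and Lipschitz maps*, Geom. Funct. Anal. 2 (1992), 137–172.

[Bo] J. Bourgain, *On Lipschitz embedding of finite metric spaces in Hilbert space*, Israel J. Math. 52 (1985), 46–52.

[CL] L. Cheng, C. Liu, *A coarsely and uniformly universal Banach space with finite cotype*, arXiv:2612.09743.

[MN1] M. Mendel, A. Naor, *Metric cotype*, Ann. of Math. 168 (2008), 247–298.

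[MN2] M. Mendel, A. Naor, *A note on dichotomies for metric transforms*, arXiv:1102.1800.

[MN3] M. Mendel, A. Naor, *Nonlinear spectral calculus and super-expanders*, Publ. Math. IHÉS 119 (2014), 1–95.

[NW] N. Nisan, A. Wigderson, *Hardness vs. randomness*, J. Comput. System Sci. 49 (1994), 149–167.

[Oh] S. Ohta, *Markov type of Alexandrov spaces of nonnegative curvature*, Mathematika 55 (2009), 177–189.

[RVW] O. Reingold, S. Vadhan, A. Wigderson, *Entropy waves, the zig-zag graph product, and new constant-degree expanders*, Ann. of Math. 155 (2002), 157–187.

[SZ] L. Sun, Y. Zhang, *The linear scale in metric cotype for Alexandrov spaces of nonnegative curvature*, arXiv:2609.08754.

[TY] A. Takatsu, T. Yokota, *Cone structure of $L^2$-Wasserstein spaces*, arXiv preprint, December 2008.

[Zo] V. Zolotov, *Markov type constants, flat tori and Wasserstein spaces*, arXiv:1610.04886.
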